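\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}

\newcommand{\bC}{\mathbb C}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bP}{\mathbb P}
\newcommand{\fz}{\mathfrak z}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{trdeg}

\title{\bf Rationally Equivalent Points on\\ Hypersurfaces of General Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
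The points of a projective variety that are rationally equivalent to some other point form a countable union of subvarieties. We prove that this union is not Zariski dense on a very general hypersurface of dimension $n\geq2$ and degree $d\geq n+300\sqrt{n+1}$, and that rational equivalence of points is then a Zariski closed relation. Non-density was known for $d\geq(3n+6)/2$ and fails for $d=n+2$, so our bound is asymptotically optimal. Both statements follow from a structure theorem: every short relation among points is accounted for by a curve of small degree.
\end{abstract}

\section{Introduction}

Let $X\subset\bP^{n+1}$ be a smooth complex hypersurface of degree $d$, with hyperplane class $H$. A rational equivalence between points of $X$ may use curves of any degree and genus. For this reason the set of equivalent pairs is, a priori, only a countable union of subvarieties of $X\times X$. We show that for very general hypersurfaces slightly beyond the Calabi--Yau degree, curves of small degree explain every such equivalence. All cycles and Chow groups have rational coefficients. For $n\geq2$ this does not change rational equivalence on $X$, by Roitman's theorem \cite{Roitman}.

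\begin{definition}\label{def:ambient}
A zero-cycle on $X$ is \emph{ambient} if its class in $\CH_0(X)$ is a multiple of $H^n$. The \emph{$k$th exceptional set} $\Exc_k(X)$ is the union of the supports of all ambient cycles supported on at most $k$ points.
\end{definition}

The set $\Exc_2(X)$ contains each point that is rationally equivalent to another point. Hence it contains all rational curves and, by translation by torsion points, all nonconstant images of abelian varieties. Lang \cite{Lang} conjectured that these curves and images are not Zariski dense when $X$ is of general type, that is, when $d\geq n+3$. The same question for rationally equivalent points is a stronger form of his conjecture. For very general hypersurfaces it was taken up by Coskun and Riedl \cite{CR}.

\begin{example}[Curves of high contact]\label{eg:contact}
For a curve $\Gamma\not\subset X$, the cycle $\Gamma\cdot X$ is ambient. If two lines cut out $(d-1)p+o$ and $(d-1)p'+o$, then $p$ and $p'$ are rationally equivalent. Lines may be replaced by \emph{rational normal curves}, by which we mean irreducible curves of degree $e$ that span a $\bP^e$. Those meeting $X$ in only two points have expected dimension $n-e(d-n-2)$. So one expects more and more kinds of equivalences as $d$ approaches $n$.
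\end{example}

Table \ref{tab:history} collects what was known for very general $X$. Below degree $(3n+6)/2$, Riedl and Yang bound the dimension of each family of equivalent points, but this leaves open whether infinitely many families are dense together. For longer relations, Fakhruddin \cite{Fakhruddin} proved that any $k$ points are linearly independent once $d$ is large. Huang, Kadets and Martin \cite{HKM} obtained Cayley--Bacharach conditions on effective ambient cycles for $d\geq2n+3$.

\begin{table}[ht]
\centering
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|}
\hline
Degree & Points equivalent to another point & Source\\
\hline
$d\geq2n+3$ & none & Voisin \cite{Voisin94,Voisin96}\\
$d=2n+2$ & none & Chen--Lewis--Sheng \cite{CLS}\\
$d\geq(3n+6)/2$ & lie on special lines; not dense & Coskun--Riedl \cite{CR}\\
$d\geq n+3$ & countable union, codimension $\geq d-n-2$ & Riedl--Yang \cite{RY}\\
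$d=n+2$ & include the general point & Riedl--Yang \cite{RY}\\
\hline
\end{tabular}
\caption{Earlier results for very general hypersurfaces of dimension $n\geq2$.}\label{tab:history}
\end{table}

Our main result lowers the coefficient $3/2$ to its optimal value $1$. Throughout, \emph{very general} means that the coefficients of an equation of $X$ are algebraically independent over $\bQ$.

\begin{theorem}\label{thm:main}
Let $X\subset\bP^{n+1}$ be a very general hypersurface of dimension $n\geq2$ and degree $d\geq n+300\sqrt{n+1}$. Then $\Exc_2(X)$ is not Zariski dense in $X$. Moreover, the pairs of rationally equivalent points form a Zariski closed subset of $X\times X$.
\end{theorem}

We deduce this from a description of all short relations.

\begin{theorem}\label{thm:structure}
Let $n,k\geq1$, and let $X\subset\bP^{n+1}$ be a very general hypersurface of degree $d\geq n+200\sqrt{k(n+1)}$. Let $Z$ be an ambient cycle supported on at most $k$ points. Then there is a reduced curve $\Gamma\subset\bP^{n+1}$ of degree less than $6\sqrt{k(n+1)}$, with components $\Gamma_j$, such that
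\begin{equation}\label{eq:structure}
Z\;=\;\sum_{\Gamma_j\not\subset X}\lambda_j\,\Gamma_j\cdot X\;+\;Z'
\end{equation}
as cycles. Here $\lambda_j\in\bQ$, and $Z'$ is supported on the components of $\Gamma$ contained in $X$.
\end{theorem}

When $2k\leq d-n$, the $\Gamma_j$ can be taken to be rational normal curves, as in Example~\ref{eg:contact}; see Theorem \ref{thm:nondense}. We have not optimized the constants, and Theorem \ref{thm:main} improves the degree range of \cite{CR} only for large $n$. We do not settle the remaining $O(\sqrt n)$ degrees of general type.

The proof has two parts. First we fix $Z$ and study the equations on which it stays ambient. We add variables, following the method of Riedl and Yang \cite{RY} but allowing weights, until the conormal vectors of this family have low rank. The family then contains a translate of the ideal of a curve. Second, we degenerate inside this translate and apply reciprocity in Milnor $K$-theory. This takes the place of Mumford's argument with holomorphic forms \cite{Mumford}.

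Section \ref{sec:prelim} contains preliminaries on ambient cycles and base loci. Sections \ref{sec:conormal} and \ref{sec:reciprocity} carry out the two parts of the proof, and are independent of each other. Section \ref{sec:recovery} combines them to prove Theorem \ref{thm:structure}. In Section \ref{sec:rnc} we identify the curves that occur and prove Theorem \ref{thm:main}.

\section{Ambient cycles and base loci}\label{sec:prelim}

Here we collect the elementary facts used later.

\subsection{Weighted hypersurfaces}

Let $S$ be a polynomial ring over a field of characteristic zero, in at least three variables of positive degrees, and put $\bP=\Proj S$. This is a finite quotient of a projective space, so $\CH_1(\bP)\cong\bQ$ is generated by the class of any curve. A nonzero form $f$ defines a $\bQ$-Cartier divisor $V(f)$. We write $D\cdot f$ for its intersection with a cycle $D$. A zero-cycle is \emph{ambient on $V(f)$} if its class lies in the image of the intersection map $\CH_1(\bP)\to\CH_0(V(f))$. This extends Definition \ref{def:ambient}.

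\begin{lemma}\label{lem:ambient}
Ambient cycles have the following properties.
\begin{enumerate}
\item[(a)] A cycle is ambient if and only if it becomes ambient over an extension field.
\item[(b)] Let $Y\subset S_d$ be an irreducible variety of forms vanishing on $Z$. If $Z$ is ambient for the generic point of $Y$, then it is ambient on $V(f)$ for every nonzero $f\in Y(K)$ and every extension field $K$.
\item[(c)] Let $S'\to S$ be a graded surjection sending $f'$ to $f$. A cycle that is ambient on $V(f)$ is ambient on $V(f')$.
\item[(d)] An ambient cycle restricts to zero in $\CH_0(V(f)\setminus V(a))$ for every form $a$ of positive degree.
\end{enumerate}
\end{lemma}

\begin{proof}
Field extension is injective on rational Chow groups, which gives (a). For (b), choose a curve $D$ over the ground field with $D\not\subset V(f)$. On the generic hypersurface, $Z$ is equivalent to a multiple of the cycle cut by $D$. Specialize this relation \cite[\S20.3]{Fulton} along a discrete valuation ring that dominates the local ring of $Y$ at $f$, and use (a). Part (c) is the projection formula. For (d), represent the generator of $\CH_1(\bP)$ by a curve inside $V(a)$.
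\end{proof}

\subsection{Linear systems of small codimension}

Let $S^0=\bC[x_0,\ldots,x_{n+1}]$ have the standard grading. Put $\chi(j)=\binom{j+2}{2}$ for $j\geq0$ and $\chi(j)=0$ for $j<0$.

\begin{lemma}\label{lem:conditions}
(a) If $W\subset S^0_j$ has codimension less than $\binom{i+j}{i}$, then its base locus has dimension less than $i$.

(b) A reduced curve $D$ of degree $e$ imposes at least $\chi(j)-\chi(j-e)$ conditions on $S^0_j$. For each finite set $\Omega$ disjoint from $D$, some form of degree $e$ vanishes on $D$ and at no point of $\Omega$.
\end{lemma}

\begin{proof}
A variety of dimension $i$ has a linear projection onto $\bP^i$, so it imposes at least $\binom{i+j}{i}$ conditions. A general projection to $\bP^2$ maps $D$ onto a reduced curve of degree $e$ that misses the image of $\Omega$. Pulling back forms from $\bP^2$ proves (b).
\end{proof}

The next lemma will let us set aside the curves that lie inside the hypersurface.

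\begin{lemma}\label{lem:split}
Let $s\geq1$, and let $W\subset S^0_s$ have codimension at most $s^2/2$. Then the base locus of $W$ has dimension at most one, and the union $\Gamma$ of its curves has degree less than $s$.

Let $\Gamma'$ be a union of components of $\Gamma$, and let $\Omega$ be a finite set disjoint from $\Gamma'$. There are nonzero forms $R_0,G$ with $R_0G\in W$ and $\deg G>0$, such that $R_0$ vanishes at no point of $\Omega$ and $V(G)$ contains no component of $\Gamma'$.
\end{lemma}

\begin{proof}
Since $s^2/2\leq\chi(s)-2$, the first statement follows from Lemma \ref{lem:conditions}.

For a nonzero form $R_0$ of degree $e\leq s$, put $(W:R_0)=\{G\in S^0_{s-e}:R_0G\in W\}$. Consider those $R_0$ that vanish at no point of $\Omega$ and satisfy
\[
\operatorname{codim}\,(W:R_0)\;\leq\;\chi(s-e)-2.
\]
The constant $1$ qualifies, and every such form has $e<s$. Choose one of maximal degree.

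Suppose that $(W:R_0)$ vanishes on a component $D$ of $\Gamma'$ of degree $e'$. By Lemma \ref{lem:conditions}(b), it has codimension at most $\chi(s-e-e')-2$ in the space $I_D(s-e)$ of forms vanishing on $D$. In particular $e+e'<s$. Take $R_1$ of degree $e'$ vanishing on $D$ and at no point of $\Omega$. Multiplication by $R_1$ embeds $S^0_{s-e-e'}/(W:R_0R_1)$ in $I_D(s-e)/(W:R_0)$. So $R_0R_1$ also qualifies, contradicting maximality. A general $G\in(W:R_0)$ therefore works.
\end{proof}

\section{Conormal spaces of families of forms}\label{sec:conormal}

In this section we enlarge the family of equations on which a cycle is ambient until it contains a large affine space.

Fix a countable algebraically closed field $\Bbbk\subset\bC$. Let $S$ be a graded polynomial ring over $\bC$. Let $\fz$ be the homogeneous ideal of a finite nonempty set of $\Bbbk$-points of $\Proj S$, and assume that some linear form vanishes at none of them. For $f\in\fz_d$, let $Y_f\subset\fz_d$ be the smallest closed subvariety defined over $\Bbbk$ that contains $f$. It is irreducible, and $f$ is a generic point of it over $\Bbbk$. Write $T\subset\fz_d$ for the tangent space to $Y_f$ at $f$.

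\begin{definition}
For $0\leq j\leq d$, set
\[
J_j=\{u\in S_j:uS_{d-j}\subset T\},\qquad h_j(f)=\dim S_j/J_j,\qquad c(f)=\dim S_d/T.
\]
\end{definition}

We have $J_j\subset\fz_j$ and $J_jS_i\subset J_{i+j}$ for $i+j\leq d$. A conormal vector of $Y_f$ is a functional on $S_d$ that kills $T$. It defines a map $S_j\to S_{d-j}^*$, and $J_j$ is the common kernel of these maps. Thus $h_j(f)$ bounds their ranks.

Recovering a linear space from conormal vectors of low rank is a known technique. For subvarieties of Grassmannians, see \cite[Chapter 4]{GKZ} in rank one and \cite{Pratt} in higher rank. The two lemmas below are also related to Clemens's use of general multipliers \cite{Clemens}, Voisin's integrability argument \cite{Voisin96}, and the classification of $1$-clustered families in \cite{CR}. We give direct proofs.

\begin{definition}
Let $0<j<d$, and put $S'=S[y]$ with $\deg y=j$ and $\fz'=\fz+(y)$. An \emph{extension of $f$ of weight $j$} is a form
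\[
f'=f+(y-g)P,
\]
where $(P,g)\in S'_{d-j}\times\fz_j$ is generic over $\Bbbk(f)$. We write $\iota:S'\to S$ for the substitution $y\mapsto g$, and $T',J'_i$ for the spaces attached to $f'$.
\end{definition}

Note that $\iota(f')=f$ and $\iota^{-1}(\fz)=\fz'$.

\begin{lemma}\label{lem:extension}
An extension of weight $j$ satisfies $J'_i\supset\iota^{-1}(J_i)$ for all $i$. Moreover,
\[
\dim\fz'_j/J'_j\;\leq\;c(f)-c(f')\qquad\text{and}\qquad h_j(f')\;\leq\;c(f).
\]
\end{lemma}

\begin{proof}
The variety $Y_{f'}$ is the closure of the image of the map $\Psi(f,P,g)=f+(y-g)P$ on $Y_f\times S'_{d-j}\times\fz_j$. Its differential is
\begin{equation}\label{eq:differential}
d\Psi(\dot f,\dot P,\dot g)=\dot f+(y-g)\dot P-\dot gP.
\end{equation}
Put $\bar P=\iota(P)$, which is generic in $S_{d-j}$ over $\Bbbk(f)$. Generic smoothness gives
\[
T'=\iota^{-1}(T+\fz_j\bar P).
\]
The first claim follows.

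For $Q\in S_{d-j}$, let $\phi_Q:\fz_j\to\fz_d/T$ be multiplication by $Q$. The map $\phi_{\bar P}$ has rank $\gamma=c(f)-c(f')$, and this is the maximal rank in the linear family $\{\phi_Q\}$. So each $\phi_Q$ is tangent at $\phi_{\bar P}$ to the variety of maps of rank at most $\gamma$. This means that $\phi_Q$ sends $A=\ker\phi_{\bar P}$ into the image of $\phi_{\bar P}$. Hence $AS_{d-j}\subset T+\fz_j\bar P$, so $\iota^{-1}(A)\subset J'_j$ and $\dim\fz'_j/J'_j\leq\gamma$. Finally,
\[
h_j(f')\leq\dim S_j/\fz_j+\gamma\leq\dim S_d/\fz_d+\dim\fz_d/T=c(f).\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:translate}
Suppose that an extension of weight one has $h_1(f')=h_1(f)$. Then $Y_f$ contains the affine space $f+M$, where
\begin{equation}\label{eq:M}
M\;=\;J_1S_{d-1}+\sum_jJ_jJ_{d-j}.
\end{equation}
\end{lemma}

\begin{proof}
Choose a smooth dense open set $Y^\circ\subset Y_f$, defined over $\Bbbk$, on which the spaces $J_j$ form vector bundles. Let $\tau$ and $\sigma$ be the maps from $Y^\circ$ to Grassmannians given by $T$ and $J_1$. After shrinking $Y^\circ$, both have constant rank.

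First, $d\tau$ kills $J_jJ_{d-j}$. Let $u,v$ be local sections of $J_j,J_{d-j}$. Then $uv$ is a section of $T$, and its derivative $\dot uv+u\dot v$ in any direction again lies in $T$. So $uv$ is in the kernel of the second fundamental form. This form is symmetric, and hence $d\tau(uv)=0$.

Second, $d\sigma$ kills $J_1S_{d-1}$. The hypothesis gives $J'_1=\iota^{-1}(J_1)$, so $J_1=J'_1\cap S_1$. This identity holds at the generic point $(f,P,g)$, and therefore on a neighborhood of it. Thus $d\sigma$ kills the first component of every vector in $\ker d\Psi$. For $u\in J_1$, formula \eqref{eq:differential} shows that
\[
\Bigl(u\bar P,\ u\,\frac{P-\bar P}{y-g},\ u\Bigr)\in\ker d\Psi.
\]
Hence $d\sigma(u\bar P)=0$. Let $u$ run over a basis defined over $\Bbbk(f)$. As $\bar P$ is generic over that field, $d\sigma$ kills $J_1S_{d-1}$ at $f$. It then does so on all of $Y^\circ$.

If every tangent space of a submanifold of $S_d$ contains a fixed subspace, then the submanifold is locally invariant under translation by that subspace. All the $J_j$ are constant on a fiber of $\tau$. So the fiber through $f$ contains $f+v$ for all small $v\in\sum J_jJ_{d-j}$, and $\sigma(f+v)=\sigma(f)$. Applying the same remark to the fiber of $\sigma$ gives $f+v+v'\in Y_f$ for all small $v'\in J_1S_{d-1}$. Now take the Zariski closure.
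\end{proof}

We apply these lemmas to a very general hypersurface.

\begin{proposition}\label{prop:family}
Let $X=V(f)\subset\bP^{n+1}$ be very general of degree $d$, and let $Z\neq0$ be an ambient cycle supported on at most $k$ points. Let $q$ be a positive integer with $k(n+1)\leq8q^4$. Put $t=4q$ and $s=4q^2$, and assume $s<d$. Then there are a ring $S=S^0[y_1,\ldots,y_{r+3}]$, a form $\tilde f\equiv f\bmod(y_1,\ldots,y_{r+3})$ of degree $d$, and a homogeneous ideal $J\subset S$ vanishing on $Z$, with these properties:
\begin{enumerate}
\item[(a)] The variables $y_1,y_2,y_3$ have degrees $4,t,s$, the other $y_i$ have degree one, and $r\leq9s/4$.
\item[(b)] The ideal $J$ contains every $y_i$. The space $W_j=J\cap S^0_j$ has codimension at most $5s/4$ for $j=1$, and at most $s^2/2$ for $j=4,t,s$.
\item[(c)] With $M$ as in \eqref{eq:M}, the cycle $Z$ is ambient for every nonzero member of $\tilde f+M\otimes K$, over every field $K\supset\bC$.
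\end{enumerate}
\end{proposition}

\begin{proof}
Let $\Bbbk$ be the algebraic closure of the field of definition of the points of $Z$, and let $\fz$ be their ideal. The coefficients of $f$ are algebraically independent over $\bQ$, so
\[
c(f)\leq\trdeg\Bbbk\leq k(n+1)\leq s^2/2.
\]
Make three successive extensions, of weights $4,t,s$. By Lemma \ref{lem:extension}, neither $c$ nor any $h_j$ increases under extension, and from now on $h_4,h_t,h_s\leq s^2/2$.

Continue with extensions of weight one. Let $\ell_i=\dim\fz_1/J_1$ after $i$ of these. By Lemma \ref{lem:extension}, the $\ell_i$ are nonincreasing and $\ell_1+\cdots+\ell_i\leq s^2/2$. Hence $\ell_{2s}\leq s/4$, and so $\ell_r=\ell_{r+1}$ for some $r$ with $2s\leq r\leq9s/4$.

The difference $h_1-\ell_i$ is the dimension of the vector space spanned by the points of $Z$. It does not depend on $i$, and it is at most $\min(k,n+2)\leq\sqrt{k(n+2)}\leq s$. Let $\tilde f$ be the form obtained at step $r$, and let $J$ be generated by its spaces $J_j$. Then $h_1(\tilde f)\leq5s/4$, and Lemma \ref{lem:translate} gives $\tilde f+M\subset Y_{\tilde f}$. Lemma \ref{lem:ambient} now yields (c).

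Finally, take the elements $y-g$ of the successive extensions as the variables $y_i$. They lie in $J$ by Lemma \ref{lem:extension}, so $W_j$ has codimension $h_j(\tilde f)$ in $S^0_j$.
\end{proof}

\section{A reciprocity obstruction}\label{sec:reciprocity}

We now determine which cycles can stay ambient when the equation varies by the ideal of a complete intersection curve. The factor $R$ below allows us to disregard a hypersurface.

\begin{proposition}\label{prop:obstruction}
Let $S$ be a graded polynomial ring over $\bC$ in $m+2\geq3$ variables, whose degrees divide $w$. Let $f,R,G_1,\ldots,G_m$ be nonzero forms with $\deg f=d$ and $\deg G_i=e_i>0$. Assume:
\begin{enumerate}
\item[(i)] $R$ is divisible by a linear form $x$, and $\deg R+e_1+\cdots+e_m+2w=d$;
\item[(ii)] $V(f,G_1,\ldots,G_m)$ is finite.
\end{enumerate}
Put $I=(RG_1,\ldots,RG_m)$ and $U=\Proj S\setminus V(R)$. Let $Z$ be a zero-cycle supported on $V(f,I)\setminus V(x)$. Suppose that $Z$ is ambient for every member of $f+I_d\otimes K$, over every field $K\supset\bC$. Then $Z|_U$ lies in the span $\mathcal N$ of the cycles $(C_j\cdot f)|_U$, where $C_j$ runs over the components of the curve $C=V(G_1,\ldots,G_m)$.
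\end{proposition}

The proof occupies the rest of the section. Write $G_{\neq i}$ for the list of all $G_l$ with $l\neq i$. By (ii), any $j$ of the forms $f,G_1,\ldots,G_m$ cut out a set of pure codimension $j$. The system $S_w$ has no base points, and it embeds the affine space $\Proj S\setminus V(x)$. Since it contains $x^w$, it separates each point of $U$ from every other point.

We begin by replacing $f$ with a general member of $f+I_d$. This changes neither the hypotheses nor $\mathcal N$. Let $\Sigma$ be a component of a surface $V(G_{\neq i})$ that meets $U$. On $\Sigma\cap U$, the system $\bC f+I_d$ has finite base locus. It is birational there, because it contains $S_w$ multiplied by $RG_i$ and a power of $x$. By Bertini's theorem we may assume that
\begin{equation}\label{eq:bertini}
\Sigma\cap V(f)\cap U\ \text{ is irreducible, for every such }\Sigma.
\end{equation}

\subsection{A symbol and its residues}

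Let $a,a'$ be forms of degree $w$ with indeterminate coefficients, let $\mu$ be one more indeterminate, and put $L=\bC(a,a',\mu)$. Set $e=e_1+\cdots+e_m$ and
\[
F=f-\mu\,aa'Rx^e.
\]

At each point of $V(F)(\bar L)$, at least two of the forms $a,a',G_1,\ldots,G_m$ are nonzero. Otherwise $aa'=0$ at the point, and hence $f=0$ there. The point then lies either in the finite set $V(f,G_1,\ldots,G_m)$, or in $V(a,a')\cap V(f,G_{\neq i})$ for some $i$. Both cases are excluded because $a$ and $a'$ are generic.

\begin{definition}
Let $\eta\in V(F)(\bar L)$ be a point at which exactly two of $a,a',G_1,\ldots,G_m$ are nonzero, say $A$ and $B$. We call the value at $\eta$ of $A^{\deg B}/B^{\deg A}$ a \emph{period}.
\end{definition}

Write $\bar L^\times_\bQ=\bar L^\times\otimes\bQ$. We evaluate functions on zero-cycles multiplicatively, with values in this vector space.

We will use Suslin's reciprocity law \cite{Suslin}; see also \cite[Proposition 7.4.4]{GS}. Let $E$ be a smooth projective curve over an algebraically closed field $K$. Each $\xi\in E(K)$ has a tame symbol $\partial_\xi:K^M_{j+1}(K(E))\to K^M_j(K)$ on Milnor $K$-groups. It satisfies $\partial_\xi\{g\}=\ord_\xi g$, and $\partial_\xi(\beta\cdot\{u\})=\partial_\xi(\beta)\cdot\{u(\xi)\}$ when $u$ is a unit at $\xi$. The law states that $\sum_\xi\partial_\xi=0$. For $j=1$ this is Weil reciprocity: $u(\operatorname{div}g)=g(\operatorname{div}u)$ when the two divisors are disjoint. Using the law to evaluate symbols on zero-cycles is standard; see for instance \cite{Totaro}.

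\begin{lemma}\label{lem:periods}
Let $Z_C$ be the part of $Z$ supported on $C$. Then $(a/a')(Z_C)$ lies in the subspace of $\bar L^\times_\bQ$ spanned by the periods.
\end{lemma}

\begin{proof}
Let $b_1,\ldots,b_m$ be new indeterminates, and let $K$ be an algebraic closure of $\bar L(b_1,\ldots,b_m)$. Extend the lexicographic monomial valuation to a valuation $v$ of $K$. Its residue field is $\bar L$, and its value group is $\bQ^m$, with basis $v(b_1),\ldots,v(b_m)$.

Send $u\in K^\times$ to the pair $(v(u),\overline{ub^{-v(u)}})$ in $\bQ^m\oplus\bar L^\times_\bQ$. Take the $(m+1)$st exterior power, and project to the summand $\bigwedge^m\bQ^m\otimes\bar L^\times_\bQ$. This defines a map
\[
\rho:K^M_{m+1}(K)\otimes\bQ\longrightarrow\bar L^\times_\bQ.
\]
To check the Steinberg relation, consider $u$ and $1-u$. If one of them has positive valuation, the other maps to zero. If they have negative valuation, their images are equal. If both are units, any wedge containing them projects to zero. By construction,
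\begin{equation}\label{eq:rho}
\rho\{u_1,\ldots,u_m,u\}=\bar u^{\,\det(v(u_1),\ldots,v(u_m))}\qquad\text{when }v(u)=0.
\end{equation}

Now put $z_i=G_i+b_ix^{e_i}$ and
\[
f_b\;=\;F+\frac{\mu\,aa'R\,z_1\cdots z_m}{b_1\cdots b_m}.
\]
Expanding the product shows that $f_b\in f+I_d\otimes K$. Let $X^\circ=V(f_b)\setminus V(aa'z_1\cdots z_m)$. Then $Z$ is supported on $X^\circ$, and $V(f_b)\setminus X^\circ$ is contained in $V(F)$.

The Laurent monomials of degree zero in $a,a',z_1,\ldots,z_m$ form a lattice of rank $m+1$, and they are units on $X^\circ$. Consider the symbol
\[
\alpha=\Bigl\{\frac{z_1^w}{a'^{\,e_1}},\ \ldots,\ \frac{z_m^w}{a'^{\,e_m}},\ \frac a{a'}\Bigr\}.
\]
Any other $m+1$ independent monomials give a nonzero rational multiple of $\alpha$. At a point $p$ of $Z$, the valuation of $z_i(p)$ is $v(b_i)$ if $G_i(p)=0$, and zero otherwise. So \eqref{eq:rho} gives
\[
\rho(\alpha(Z))=(a/a')(Z_C)^{w^m}.
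\]

By Lemma \ref{lem:ambient}(d), $Z$ is a rational combination of divisors of functions $g$ on curves in $X^\circ$. Apply reciprocity to $\{g\}\cdot\alpha$ on the smooth projective model $E$ of each curve. The points over $X^\circ$ contribute $\alpha(Z)$ in total. Thus $\alpha(Z)$ is a rational combination of symbols $\partial_\xi(\{g\}\cdot\alpha)$, where $\xi\in E$ maps to a $K$-point of $V(F)$.

Fix such a $\xi$. Under $v$, its image specializes to a point $\eta\in V(F)(\bar L)$, and $z_i$ specializes to $G_i$. Choose two of $a,a',G_1,\ldots,G_m$ that are nonzero at $\eta$. The corresponding monomial $u$ is a unit at $\xi$, and $v(u(\xi))=0$. Up to a rational factor, we may take $u$ as the last entry of $\alpha$.

If exactly two of the forms are nonzero at $\eta$, then the residue of $u(\xi)$ is a period. By \eqref{eq:rho}, $\rho(\partial_\xi(\{g\}\cdot\alpha))$ is a rational power of it. If three or more are nonzero, we may take two such monomials as the last two entries. Then the determinant in \eqref{eq:rho} vanishes, and $\xi$ contributes nothing.
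\end{proof}

\subsection{From periods to cycles}

For $p\in U(\bC)$, the value $a(p)$ is a linear form in the coefficients of $a$, defined up to scale. It gives a discrete valuation $\ord_p$ of $L$. Define a linear map $\Theta$ from $\bar L^\times_\bQ$ to zero-cycles on $U$ by
\[
\Theta(u)=\frac1{[L':L]}\sum_{p\in U(\bC)}\ord_p\bigl(N_{L'/L}\,u\bigr)\,p,
\]
where $L'$ is any finite extension of $L$ containing $u$. Conjugate elements have the same image.

Let $D$ be a zero-cycle over $\overline{\bC(a')}$, and let $a''$ be a form of degree $w$ over $\bC(a')$ that vanishes at no point of $D$. Since $S_w$ separates the points of $U$ from all others,
\begin{equation}\label{eq:theta}
\Theta\bigl((a/a'')(D)\bigr)\ \text{ is the part of $D$ supported on }U(\bC).
\end{equation}

\begin{lemma}\label{lem:theta}
The map $\Theta$ sends every period into $\mathcal N$.
\end{lemma}

\begin{proof}
Let $\eta$ be the point that defines the period. There are three cases.

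\emph{Case 1: $a$ and $a'$ are nonzero at $\eta$.} Then $\eta$ lies on some $C_j$, and the period is a power of $(a/a')(\eta)$. A point of $C_j\cap V(F)$ with $aa'R=0$ lies in $V(f,G_1,\ldots,G_m)$. It is therefore a complex point with $R=0$, and by \eqref{eq:theta} it contributes zero. So we may assume that $\eta$ is not of this kind.

The remaining points of $C_j\cap V(F)$ form the fiber over $\mu$ of the function $f/(aa'Rx^e)$ on $C_j$. They are conjugate over $L$, because $C_j$ is geometrically irreducible and $\mu$ is transcendental over $\bC(a,a')$. Hence $\Theta((a/a')(\eta))$ is a rational multiple of $\Theta((a/a')(C_j\cdot F))$.

The function $F/f$ equals $1$ at the zeros of $aa'$ on $C_j$. Weil reciprocity on the normalization gives $(a/a')(C_j\cdot F)=(a/a')(C_j\cdot f)$. By \eqref{eq:theta}, the image of this element is $(C_j\cdot f)|_U\in\mathcal N$.

\emph{Case 2: $a'$ and $G_i$ are nonzero at $\eta$.} Then $a(\eta)=0$, so $f(\eta)=0$, and $\eta$ lies on a component $\Delta$ of the complex curve $V(f,G_{\neq i})$. Up to inversion the period is $u(\eta)$, where $u=G_i^w/a'^{\,e_i}$. The points of $\Delta\cap V(a)$ are conjugate over $L$, since the incidence variety in $\Delta\times S_w$ is a vector bundle over $\Delta$. So it suffices to treat $u(\Delta\cdot a)$.

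Choose a general complex form $a''\in S_w$. Weil reciprocity gives
\[
u(\Delta\cdot a)\;=\;u(\Delta\cdot a'')\cdot(a/a'')\bigl(w\,\Delta\cdot G_i-e_i\,\Delta\cdot a'\bigr).
\]
The first factor does not involve $a$, and $\Delta\cdot a'$ contains no complex point. Therefore $\Theta(u(\Delta\cdot a))=w\,(\Delta\cdot G_i)|_U$.

This is zero if $\Delta$ misses $U$. Otherwise, let $\Sigma$ be a component of $V(G_{\neq i})$ containing $\Delta$. By \eqref{eq:bertini}, the cycle $\Sigma\cdot f$ is a positive multiple of $\Delta$ on $U$. So $(\Delta\cdot G_i)|_U$ is a multiple of $((\Sigma\cdot G_i)\cdot f)|_U$. This lies in $\mathcal N$, because $\Sigma\cdot G_i$ is a combination of the $C_j$.

\emph{Case 3: $a'(\eta)=0$.} Then $f(\eta)=0$. Fix $p\in U(\bC)$ and an extension of $\ord_p$ to $\bar L$. Under this valuation, $a$ specializes to the generic form $\bar a$ vanishing at $p$, while $a'$ stays generic and independent of $\bar a$. The point $\eta$ specializes to a point $\bar\eta\in V(f,a')$.

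Suppose that one of the two forms that are nonzero at $\eta$ vanishes at $\bar\eta$. Then $\bar\eta$ lies in $V(f,G_1,\ldots,G_m)$ or in some $V(f,\bar a,G_{\neq i})$. These sets are finite and independent of $a'$, so they miss $V(a')$, a contradiction. Thus the period is a unit for every extension of every $\ord_p$, and its image under $\Theta$ is zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:obstruction}]
The points of $Z$ in $U$ lie on $C$, so $\Theta((a/a')(Z_C))=Z|_U$ by \eqref{eq:theta}. Apply Lemmas \ref{lem:periods} and \ref{lem:theta}.
\end{proof}

\section{Recovering a curve from a relation}\label{sec:recovery}

To combine the two propositions, we need a complete intersection of small total degree inside the family of Proposition \ref{prop:family}. This is possible because all but $O(s)$ of its equations can be taken to be linear.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
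We may assume $Z\neq0$. Let $q$ be the least positive integer with $k(n+1)\leq8q^4$, and put $t=4q$ and $s=4q^2$. Then $q^4<2k(n+1)$, so
\[
s<6\sqrt{k(n+1)}\qquad\text{and}\qquad d\geq n+33s.
\]
Write $X=V(f)$, and take $S,\tilde f,J,W_j,M$ from Proposition \ref{prop:family}.

Let $\Gamma$ be the union of the curves in the base locus of $W_s$. It has degree less than $s$, by Lemma \ref{lem:split}. Let $\Gamma'$ be the union of its components contained in $X$, and let $\Gamma''$ be the union of the others. Apply Lemma \ref{lem:split} to $W_s$, $\Gamma'$ and the finite set
\[
\Omega=\bigl(\operatorname{Supp}Z\cup(\Gamma''\cap X)\bigr)\setminus\Gamma'.
\]
We obtain forms $R_0$ and $G$ with $R_0G\in W_s$.

\emph{The complete intersection.} Set $G_1=G^2$. Its zero set in $\bP^{n+1}$ has dimension $n$. For $j=n,n-1,\ldots,2$ in turn, we add a form that lowers the dimension from $j$ to $j-1$. We use
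\[
\begin{array}{ll}
\text{a general element of }W_1&\text{if }j\geq5s/4,\\
\text{the square of a general element of }W_4&\text{if }t\leq j<5s/4,\\
\text{the square of a general element of }W_t&\text{if }4\leq j<t,\\
\text{the square of a general element of }W_s&\text{if }j=2,3.
\end{array}
\]
In each case the base locus of the system has dimension less than $j$. This follows from Lemma \ref{lem:conditions}(a), since $s^2/2=8q^4$ is less than both $\binom{t+4}4$ and $\binom{s+2}2$. Call these forms $G_2,\ldots,G_n$. Their degrees sum to at most
\[
(n-1)+7\cdot\tfrac54s+2t^2+4s\;=\;n-1+\tfrac{83}4s.
\]
Complete the list to $G_1,\ldots,G_m$, with $m=n+r+3$, by appending $y_1^2,y_2^2,y_3^2,y_4,\ldots,y_{r+3}$. These have total degree at most $6s+\frac94s=\frac{33}4s$. The set $C=V(G_1,\ldots,G_m)$ is a curve in $\bP^{n+1}$, and it contains no component of $\Gamma'$.

Take $w=s$. Since $\deg R_0^2+\deg G_1=2s$, we get
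\[
\deg R_0^2+\sum_i\deg G_i+2w\;\leq\;n-1+\bigl(2+\tfrac{83}4+\tfrac{33}4+2\bigr)s\;=\;n-1+33s\;<\;d.
\]
Choose a linear form $x\in S^0$ that vanishes at no point of $\operatorname{Supp}Z\cup\Omega$. Let $R$ be $R_0^2$ times the positive power of $x$ for which condition (i) of Proposition \ref{prop:obstruction} holds. Each $RG_i$ is divisible by an element of $J_1$ or by the square of a form in $J$. So the ideal $I=(RG_1,\ldots,RG_m)$ vanishes on $Z$, and $I_d\subset M$.

\emph{The equation.} Put $f_1=\tilde f+u^2P$, with $u\in W_s$ and $P\in S^0_{d-2s}$ general. Then $f_1+I_d\subset\tilde f+M$. Consider a component $C_j$ of $C$.

If $C_j\subset\Gamma$, then $C_j\subset\Gamma''$. On it $f_1$ agrees with $f$, which is not identically zero.

If $C_j\not\subset\Gamma$, then $u$ is not identically zero on $C_j$. As $P$ varies, the restrictions $f_1|_{C_j}$ fill an affine space of dimension at least two. The sections whose zeros lie in a fixed finite set form only finitely many lines. So for general $P$, the form $f_1$ is not identically zero on $C_j$, and it has a zero outside any prescribed finite set. When $C_j\not\subset V(R)$, we arrange such a zero off $V(R)$, off $\operatorname{Supp}Z$, and off the other components of $C$.

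\emph{Conclusion.} Condition (ii) now holds for $f_1$. By Propositions \ref{prop:family}(c) and \ref{prop:obstruction},
\[
Z=\sum_{C_j\not\subset V(R)}\lambda_j\,C_j\cdot f_1\qquad\text{outside }V(R).
\]
For $C_j\not\subset\Gamma$, comparing coefficients at the zero just chosen gives $\lambda_j=0$. The remaining $C_j$ are components of $\Gamma''$, and for them $C_j\cdot f_1=C_j\cdot X$. The cycle $Z'=Z-\sum\lambda_jC_j\cdot X$ is supported on $V(R)\cap(\Omega\cup\Gamma')$. Since $R$ vanishes at no point of $\Omega$, it is supported on $\Gamma'$.
\end{proof}

\section{Rational normal curves}\label{sec:rnc}

In this section we count parameters for the curves in Theorem \ref{thm:structure} and deduce Theorem~\ref{thm:main}. Throughout, $X=V(f)\subset\bP^{n+1}$ is very general of degree $d$.

\begin{lemma}\label{lem:count}
Let $D$ be an irreducible curve of degree $e\leq d$, and let $p_1,\ldots,p_\nu\in D\cap X$. Suppose that either $D\subset X$, or these are all the points of $D\cap X$.
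\begin{enumerate}
\item[(a)] If $D$ is not a rational normal curve, then $e(d-n-e)\leq\nu+1$.
\item[(b)] If $D$ is a rational normal curve, then each $p_i$ has transcendence degree at most $n-2+\nu-e(d-n-2)$ over $\bQ(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $D$ is defined over a field of transcendence degree $\delta$, and that it imposes $h$ conditions on $S^0_d$. Then $D$ and the $p_i$ are defined over an algebraically closed field $\Bbbk$ of transcendence degree at most $\delta+\nu$. On the normalization of $D$, the form $f$ is zero or has a divisor defined over $\Bbbk$. So $f$ lies in a linear space over $\Bbbk$ of codimension at least $h-1$. As $f$ is very general,
\begin{equation}\label{eq:count}
0\;\leq\;\trdeg\bigl(\Bbbk(f)/\bQ(f)\bigr)\;\leq\;\delta+\nu+1-h.
\end{equation}
For a rational normal curve, $\delta\leq(e+1)(n+2)-4$ and $h=ed+1$. This gives (b).

For (a), choose coordinates over $\bQ$ such that the first three define a birational morphism from $D$ to a plane curve of degree $e$. The plane curve depends on at most $e(e+3)/2$ parameters. It determines the normalization of $D$ and the pullback of $\mathcal O(1)$, whose space of sections has dimension at most $e+1$. Since $D$ does not span a $\bP^e$, the other $n-1$ coordinates lie in a subspace of dimension at most $e$. They depend on at most $e+e(n-1)$ parameters. Thus $\delta\leq e(e+3)/2+en$. Lemma \ref{lem:conditions}(b) gives $h\geq ed-e(e-3)/2$. Substituting in \eqref{eq:count} proves (a).
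\end{proof}

For the next two theorems, assume $d\geq n+200\sqrt{k(n+1)}$, and put $B=6\sqrt{k(n+1)}$. Then $d-n>33B$. By Lemma \ref{lem:count}(a) with $\nu=0$, every irreducible curve in $X$ of degree less than $B$ is a rational normal curve.

\begin{theorem}\label{thm:closed}
For any $n_1,\ldots,n_k\in\bQ$, the set of $(p_1,\ldots,p_k)\in X^k$ such that $\sum n_ip_i$ is ambient is Zariski closed.
\end{theorem}

\begin{proof}
A point $p$ on a rational curve $D\subset X$ of degree $e$ is ambient, since $D\cdot X$ has class $ed\,[p]$. So every cycle of the form \eqref{eq:structure} with $\deg\Gamma<B$ is ambient. By Theorem \ref{thm:structure}, our set consists exactly of the tuples for which $\sum n_ip_i$ has this form.

The curves $\Gamma$ vary in a family of finite type. For given $\Gamma$ and $p_i$, whether \eqref{eq:structure} can be solved depends only on the incidences among the points, the components and $X$, and on the intersection multiplicities. There are finitely many such patterns, and each is a constructible condition. Hence our set is constructible.

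The locus where a family of zero-cycles is rationally trivial is a countable union of closed subsets \cite{Mumford}. Over $\bC$, a constructible set with this property is closed.
\end{proof}

\begin{theorem}\label{thm:nondense}
Assume in addition that $2k\leq d-n$. Then the curve $\Gamma$ in Theorem \ref{thm:structure} can be chosen to be a union of rational normal curves. The closure of $\Exc_k(X)$ has codimension at least $d-n-k-B>0$ in $X$.
\end{theorem}

\begin{proof}
Discard the components $\Gamma_j\not\subset X$ with $\lambda_j=0$. Let $D\not\subset X$ be a remaining component, of degree $e$. By \eqref{eq:structure}, each point of $D\cap X$ lies in $\operatorname{Supp}Z$ or on another component of $\Gamma$. By Lemma \ref{lem:conditions}(b), the other components lie on a hypersurface of degree less than $B-e$ that does not contain $D$. So $D\cap X$ has at most $k+e(B-e)$ points.

If $D$ were not a rational normal curve, Lemma \ref{lem:count}(a) would give $e(d-n-B)\leq k+1$. This is false, since $d-n-B\geq k+\frac12(d-n)-B>k+1$.

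Now consider all rational normal curves of any degree $e<B$ that lie in $X$ or meet it in at most $k+eB$ points. The points of $X$ on these curves form a constructible set defined over $\bQ(f)$, and this set contains $\Exc_k(X)$. By Lemma \ref{lem:count}(b), its dimension is at most
\[
\max_{e\geq1}\,\bigl(n-2+k-e(d-n-2-B)\bigr)\;=\;n-(d-n-k-B).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $k=2$, and note that $200\sqrt2<300$. The first statement is Theorem \ref{thm:nondense}. A cycle of degree zero is ambient exactly when it is rationally trivial. So the second statement is Theorem \ref{thm:closed} with $(n_1,n_2)=(1,-1)$.
\end{proof}

For fixed $n$, Theorem \ref{thm:closed} allows $k$ to grow like a constant times $d^2$. This order of growth cannot be improved.

\begin{example}[Torsion on a plane section]
Let $X$ be as in Theorem \ref{thm:main}, and let $D$ be a smooth plane section through a general point. It has genus $g=\binom{d-1}2$. The tuples $(p_0,\ldots,p_g)$ for which $p_1+\cdots+p_g-gp_0$ is torsion in the Jacobian are dense in $D^{g+1}$, and each gives an ambient cycle on $X$. If the conclusion of Theorem \ref{thm:closed} held for $k=g+1$, then every tuple would give one. Setting $p_2=\cdots=p_g=p_0$, all points of $D$ would be rationally equivalent on $X$. This contradicts Theorem \ref{thm:main}.
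\end{example}

We end with the range that our method does not reach.

\begin{question}
Does Theorem \ref{thm:main} hold for every $d\geq n+3$?
\end{question}

When $d-n$ is much smaller than $\sqrt n$, Example \ref{eg:contact} predicts equivalences coming from rational normal curves of degree $e$ much larger than $d-n$. A complete intersection curve containing one of these needs at least $e-1$ nonlinear equations, which violates the degree condition in Proposition \ref{prop:obstruction}. A different degeneration would be needed there.

\begin{thebibliography}{99}
\small

\bibitem{CLS} X.~Chen, J.~D.~Lewis and M.~Sheng, \emph{Rationally inequivalent points on hypersurfaces in $\bP^n$}, Adv. Math. 384 (2021); arXiv:1707.02036.

\bibitem{Clemens} H.~Clemens, \emph{Lower bounds on genera of subvarieties of generic hypersurfaces}, Comm. Algebra 31 (2003).

\bibitem{CR} I.~Coskun and E.~Riedl, \emph{Clustered families and applications to Lang-type conjectures}, Proc. London Math. Soc. 125 (2022); arXiv:2010.11301.

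\bibitem{Fakhruddin} N.~Fakhruddin, \emph{Zero cycles on generic hypersurfaces of large degree}, arXiv:math/0208179.

\bibitem{Fulton} W.~Fulton, \emph{Intersection Theory}, 2nd ed., Springer, 1998.

\bibitem{GKZ} I.~M.~Gelfand, M.~M.~Kapranov and A.~V.~Zelevinsky, \emph{Discriminants, Resultants, and Multidimensional Determinants}, Birkh\"auser, 1994.

\bibitem{GS} P.~Gille and T.~Szamuely, \emph{Central Simple Algebras and Galois Cohomology}, Cambridge University Press, 2006.

\bibitem{HKM} Y.~Huang, B.~Kadets and O.~Martin, \emph{Low degree subvarieties of universal hypersurfaces}, arXiv:2506.08848.

\bibitem{Lang} S.~Lang, \emph{Hyperbolic and Diophantine analysis}, Bull. Amer. Math. Soc. 14 (1986), 159--205.

\bibitem{Mumford} D.~Mumford, \emph{Rational equivalence of $0$-cycles on surfaces}, J. Math. Kyoto Univ. 9 (1969), 195--204.

\bibitem{Pratt} E.~Pratt, \emph{Conormal rank of subvarieties of Grassmannians}, arXiv preprint, September 2026.

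\bibitem{RY} E.~Riedl and D.~Yang, \emph{Applications of a Grassmannian technique in hypersurfaces}, arXiv:1806.02364.

\bibitem{Roitman} A.~A.~Roitman, \emph{The torsion of the group of $0$-cycles modulo rational equivalence}, Ann. of Math. 111 (1980), 553--569.

\bibitem{Suslin} A.~A.~Suslin, \emph{Reciprocity laws and the stable rank of polynomial rings}, Izv. Akad. Nauk SSSR Ser. Mat. 43 (1979), 1394--1429.

\bibitem{Totaro} B.~Totaro, \emph{Milnor $K$-theory is the simplest part of algebraic $K$-theory}, $K$-Theory 6 (1992), 177--189.

\bibitem{Voisin94} C.~Voisin, \emph{Variations de structure de Hodge et z\'ero-cycles sur les surfaces g\'en\'erales}, Math. Ann. 299 (1994), 77--103.

\bibitem{Voisin96} C.~Voisin, \emph{On a conjecture of Clemens on rational curves on hypersurfaces}, J. Differential Geom. 44 (1996), 200--213; correction, 49 (1998), 601--611.

\end{thebibliography}

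\end{document}
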